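# Mullins–Sekerka flows that coarsen at the rate $t^{1/3}$ for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kohn–Otto bound says that the Mullins–Sekerka flow cannot coarsen faster than $t^{1/3}$. We prove that this bound is attained. For every sufficiently small fixed volume fraction $\phi$, we construct a solution of the full three-dimensional free boundary problem whose interfacial area per unit volume is comparable to $\phi t^{-1/3}$ for all $t\ge2$. Its droplet size distribution can be kept forever close to any of the self-similar Lifshitz–Slyozov–Wagner profiles. The proof builds on Eichenberg's idea of reversing time and inserting particles.

## 1. Introduction

### 1.1 The problem and previous results

The Mullins–Sekerka flow moves a set $\Omega(t)\subset\mathbb R^3$, with indicator function $\chi$, according to
$$\partial_t\chi=\Delta u\ \text{ in }\mathbb R^3,\qquad u=H\ \text{ on }\partial\Omega(t).\tag{1}$$
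Here $H$ is the mean curvature, equal to $1/R$ on a sphere of radius $R$. This flow is the sharp-interface limit of the Cahn–Hilliard equation and the standard model of Ostwald ripening.

Let $\phi$ be the volume fraction and $E$ the interfacial area per unit volume. Lifshitz, Slyozov and Wagner (LSW) predicted in 1961 that $E\sim\phi t^{-1/3}$ for small $\phi$. The best rigorous results known to me are the following.

* **One-sided bounds.** Kohn and Otto [KO] proved a time-averaged form of $E\gtrsim t^{-1/3}$ for Cahn–Hilliard dynamics. For (1), Conti, Niethammer and Otto [CNO] proved a time-averaged form of $E\gtrsim\phi t^{-1/3}$. These bounds are uniform in the system size. They apply after a time determined by a negative Sobolev norm $L$ of the initial density fluctuation, taken per unit volume.
* **Dilute limits.** Niethammer [N] and Niethammer–Otto [NO] derived LSW-type equations from models with spherical particles. Alikakos–Fusco [AF] treated finitely many nearly spherical particles. These results do not give coarsening through an unbounded range of scales at fixed $\phi>0$.
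* **Reduced models.** The mean-field LSW equation has a one-parameter family of self-similar solutions; see Niethammer–Pego [NP]. Eichenberg [E] constructed solutions with the scaling rate for a one-dimensional nearest-neighbour lattice model.

A matching upper bound on $E$ cannot hold for all solutions, since arrays of equal balls are stationary. The sharpness problem asks whether *any* solution of (1) at fixed positive volume fraction sustains the $t^{1/3}$ law. To my knowledge this has been open, although I have had to rely on memory of the literature. We answer it affirmatively.

### 1.2 Results

For $a\ge a_*=(9/4)^{1/3}$ let
$$F(z)=1-az+z^3/3,$$
and let $z_1$ be the first positive zero of $F$. The **LSW profile** $\mu_a$ is the probability measure on $[0,z_1]$ defined by
$$\mu_a((z,z_1])=\exp\Big(-\int_0^z\frac{s^2}{F(s)}\,ds\Big).$$
The classical profile is $\mu_{a_*}$. Put
$$m=\int\frac{z^3}3\,d\mu_a,\qquad \gamma_a=\frac1m\int z^2\,d\mu_a .$$
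For non-integer $s$, we write $\|\cdot\|_s$ for the norm of the Hölder space $C^s(S^2)$.

A **droplet solution** is a locally finite union of droplets with disjoint closures. Droplet $k$ is *alive* for $t<\tau_k$ and shrinks to a point as $t\uparrow\tau_k$. While it is alive, its boundary is parametrized by
$$X_k(\omega,t)=c_k(t)+R_k(t)(1+h_k(\omega,t))\,\omega,\qquad\omega\in S^2 .$$
We require the following.

* The functions $c_k$, $R_k>0$ and $h_k\in C^{1/2}$ are locally Lipschitz in $t<\tau_k$, and $h_k$ is bounded in $C^{7/2}$.
* The potential $u$ is locally integrable, and $\partial_t\chi=\Delta u$ holds in space-time distributions, including across extinction times.
* For almost every $t$, the function $u(\cdot,t)$ is continuous and equals $H$ on $\partial\Omega(t)$.

Thus, for almost every $t$, the potential is harmonic off the interface, and the normal velocity equals the jump of $\partial_nu$ pointwise.

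**Theorem.** Let $a>a_*$. There are $\eta_0,C>0$, depending only on $a$, with the following property. Let
$$0<\eta\le\eta_0,\qquad 0<\varepsilon\le\eta^{20},\qquad K\in\mathbb N\cup\{\infty\},\qquad T=\eta^28^K>2 .$$
Put $\phi=4\pi m\varepsilon^3$ and $x_k=k/\varepsilon$ for $k\in\mathbb Z^3$. Then (1) has a droplet solution on $I=[2,T]\cap\mathbb R$, periodic with period $2^K/\varepsilon$ if $K<\infty$, such that the following hold for $t\in I$.

1. $\Omega(2)$ is a union of balls centred at points $x_k$. Each living droplet lies in $B(x_k,2t^{1/3})$ and satisfies $\|h_k\|_{7/2}\le C\eta^2$.
2. We have $\chi-\phi=\Delta\psi$ with $|\nabla\psi|\le Ct^{1/3}$. In particular, the volume fraction is $\phi$. For almost every $t$, we have $|u|\le Ct^{-1/3}$ at distance at least $t^{1/3}$ from $\Omega(t)$.
3. Let $Q$ be a cube of side at least $\eta^{-5}\varepsilon^{-1}t^{1/3}$, or a period cell. If $\|\varphi\|_{C^1[0,2]}\le1$, then
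$$\Big|\frac{t}{\varepsilon^3|Q|}\sum_{k\text{ alive},\ x_k\in Q}\varphi\Big(\frac{R_k(t)}{t^{1/3}}\Big)-\int\varphi\,d\mu_a\Big|\le C\eta .\tag{2}$$
Moreover,
$$\Big|\frac{\operatorname{Area}(\partial\Omega(t)\cap Q)}{|Q|}-\gamma_a\phi t^{-1/3}\Big|\le C\eta\,\phi t^{-1/3}.\tag{3}$$

**Corollary A (sharpness).** There are universal constants $c,C>0$ such that, for every sufficiently small $\phi$, some solution with volume fraction $\phi$ satisfies
$$c\phi t^{-1/3}\le E(t)\le C\phi t^{-1/3}\qquad\text{for all }t\ge2,$$
where $E(t)$ is measured on any sufficiently large cube. On tori of arbitrarily large side $\ell$, there are solutions with $L(2)\le C$ that satisfy the same bounds for $2\le t\le c\phi\ell^3$.

This is the case $a=2$, $\eta=\eta_0$ of the theorem. So the bound of [CNO] is optimal in both $t$ and $\phi$. The time range on the torus is also optimal up to a constant, since the isoperimetric inequality gives $E\gtrsim\phi(\phi\ell^3)^{-1/3}$.

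**Corollary B (every profile persists).** Fix $a\ge a_*$ and a tolerance. For every sufficiently small $\phi$, some global solution has its rescaled size distribution within that tolerance of $\mu_a$ for all time, in the sense of (2).

For $a=a_*$, use that $\mu_a\to\mu_{a_*}$ weakly as $a\downarrow a_*$. In particular, a small positive volume fraction does not drive all coarsening solutions to one universal profile.

Our initial data are specially constructed. We make no claim about generic data, other dimensions or the diffuse-interface equation.

### 1.3 Method

The key idea of [E] is that, in reversed time, mass exchange is stable and extinction becomes insertion. The insertions can be chosen freely, and they are used to correct local averages. Two new obstacles arise for (1).

First, (1) is ill-posed backward in time. We therefore solve for the radii backward and for the shapes and centres forward, as in the Lyapunov–Perron method.

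Second, insertion in [E] lengthens the lattice and so dilutes excess mass. Here space is fixed and volume is conserved, so density errors from infinitely many scales could accumulate. We prevent this by making the insertion rate respond to the *Newtonian potential* of the density error (Lemma 4).

One application of the Schauder–Tychonoff theorem couples these ingredients. Throughout, constants depend only on $a$, and $\eta_0$ is decreased as needed.

## 2. One droplet

Let $\Lambda$ act as multiplication by $l$ on spherical harmonics of degree $l$. Decompose functions on $S^2$ as $f=f^0+f^1\cdot\omega+f^\perp$, according to degrees $0$, $1$ and $\ge2$. Put $G(x)=1/(4\pi|x|)$ and
$$S_hj(\omega)=\int_{S^2}G\big((1+h(\omega))\omega-(1+h(\omega'))\omega'\big)\,j(\omega')\,d\omega' .$$
We use two standard facts.

**(A)** For $0<\alpha<1$, the map $h\mapsto S_h$ is real analytic from a neighbourhood of $0$ in $C^{1+\alpha}$ to $\mathcal L(C^\alpha,C^{1+\alpha})$ [LR]. The operator $S_0=(2\Lambda+1)^{-1}$ is an isomorphism between these spaces.

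**(B)** Let $(\pi_i)_{i\ge0}$ be a smooth dyadic partition of unity on $[0,\infty)$, with $\operatorname{supp}\pi_i\subset[2^{i-1},2^{i+1}]$ for $i\ge1$. For non-integer $s>0$,
$$\|f\|_s\asymp\sup_i2^{is}\|\pi_i(\Lambda)f\|_{L^\infty}.$$
For $b\in C_c^\infty(1/4,4)$, we have $\|b(2^{-i}\Lambda)\|_{L^\infty\to L^\infty}\le C\|b\|_{C^3}$ uniformly in $i$. See [NPW, DX].

Consider a droplet $X=c+R(1+h)\omega$ with $h=h^\perp$. In this section $\chi$ denotes its indicator function. Encode its velocity by
$$P=R^2\dot R+R^2\dot c\cdot\omega+R^3\dot h .$$
Its vector area element is $R^2[(1+h)^2\omega-(1+h)\nabla h]\,d\omega$. Hence $\dot\chi$ is the push-forward under $X$ of $J_hP\,d\omega$, where
$$J_hP=(1+h)^3P^0+P^1\cdot[(1+h)^2\omega-(1+h)\nabla h]+(1+h)^2P^\perp .$$
Note that $J_0$ is the identity.

The mean curvature is $R^{-1}\mathcal H(h)$. The map $\mathcal H:C^{3+\alpha}\to C^{1+\alpha}$ is smooth near $0$, and
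$$\mathcal H(h)=1+\tfrac12(\Lambda-1)(\Lambda+2)h+O(\|h\|_{3+\alpha}^2).$$
For $\beta\in[-1,1]$ define
$$A_\beta=\tfrac12(2\Lambda+1)(\Lambda-1)(\Lambda+2)-\beta(\Lambda-2),$$
$$\mathcal N(h,\beta,g)=(S_hJ_h)^{-1}\big(1+\beta+g-\mathcal H(h)\big)-\beta+A_\beta h .$$
The operator $A_\beta$ is the two-phase form of the classical linearization of Mullins and Sekerka.

**Lemma 1.** For small $\|h\|_{7/2}$,
$$\|\mathcal N(h,\beta,g)\|_{1/2}\le C\big(\|h\|_{7/2}^2+\|g\|_{3/2}\big).$$
If $u=U-G*\dot\chi$ and $R\,U\circ X=1+\beta+g$, then $u=H$ on the droplet boundary if and only if
$$P=\beta-A_\beta h+\mathcal N(h,\beta,g).\tag{4}$$

*Proof.* The equivalence follows from $(G*\dot\chi)\circ X=R^{-1}S_hJ_hP$.

For the estimate, write $h'=h(\omega')$ and use
$$|(1+h)\omega-(1+h')\omega'|^2=(1+h)(1+h')|\omega-\omega'|^2+(h-h')^2 .$$
This shows that the linear term of $S_h1$ is $-\frac12(h+S_0h)$. The linear term of $J_h1$ is $3h$. By (A), up to errors $O(\|h\|_{7/2}^2)$ in $C^{1/2}$,
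$$(S_hJ_h)^{-1}1=1-S_0^{-1}\big(\tfrac52S_0h-\tfrac12h\big)=1+(\Lambda-2)h,$$
$$(S_hJ_h)^{-1}(1-\mathcal H(h))=-A_0h .$$
These terms cancel in the definition of $\mathcal N$. Finally, $\|(S_hJ_h)^{-1}g\|_{1/2}\le C\|g\|_{3/2}$. ∎

The next lemma is a maximal regularity estimate of Da Prato–Grisvard type.

**Lemma 2.** Let $\beta(s)\in[-1,1]$ and $f=f^\perp$ be measurable, with $\|f(s)\|_{1/2}\le\delta$. The solution $h=h^\perp$ of
$$\partial_sh=-A_{\beta(s)}h+f,\qquad h(0)=0,$$
satisfies $\|h\|_{7/2}+\|\partial_sh\|_{1/2}\le C\delta$, uniformly in $s\ge0$.

*Proof.* Solve mode by mode. The propagator over an interval of length $r$ is $e^{-rA_{\bar\beta}}$, where $\bar\beta\in[-1,1]$ is the average of $\beta$. The symbol of $A_{\bar\beta}$ is a cubic polynomial with bounded coefficients, and it is at least $l^3$ for real $l\ge2$. By (B),
$$\|e^{-rA_{\bar\beta}}\pi_i(\Lambda)f\|_{L^\infty}\le Ce^{-c8^ir}\,2^{-i/2}\delta .$$
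For $i\le2$ this follows instead from finite dimensionality. Duhamel's formula gives $\|\pi_i(\Lambda)h\|_{L^\infty}\le C2^{-7i/2}\delta$. Now apply (B) and the equation. ∎

## 3. Backward dynamics and the insertion rule

Since $a>a_*$, we have $F'(z_1)<0$, that is, $z_1^2<a$. Then $az_1=1+z_1^3/3<1+az_1/3$, so $az_1<3/2$. Fix $z_2>z_1$ with
$$F(z_2)<0,\qquad z_2^2<a,\qquad az_2<3/2 .$$
In particular, $z_2^3<3/2$.

A ball of radius $R=t^{1/3}z$ in the ambient potential $t^{-1/3}(a+v)$ obeys $R^2\dot R=(a+v)z-1$. We allow an error $e$ and prescribe the extinction time $\tau\ge2$:
$$\frac d{dt}\Big(\frac{tz^3}3\Big)=(a+v)z-1+e\quad(2\le t\le\tau),\qquad z=0\quad(t\ge\tau).\tag{5}$$
For $t<\tau$, write $r=\log(\tau/t)$ and $\hat r=\min(r,1)$.

**Lemma 3.** If $v,e$ are sufficiently small in $L^\infty(2,\infty)$, then (5) has a unique solution. It has the following properties.

(a) $c\hat r^{1/3}\le z\le z_2$ for $t<\tau$.

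(b) For two inputs with the same $\tau>t$,
$$|z(t)/\tilde z(t)-1|\le C\big(\|v-\tilde v\|_{L^\infty(t,\infty)}+\|e-\tilde e\|_{L^\infty(t,\infty)}\big).$$

(c) For fixed $v,e$, the value $z(t)$ is nondecreasing in $\tau$ and uniformly $\frac13$-Hölder in $\log\tau$.

(d) If $\tau$ converges and $v,e$ converge weak-*, then $z$ converges uniformly.

*Proof.* For $y=z^3/3$ the problem reads
$$\frac{dy}{dr}=F(z)-vz-e,\qquad y(0)=0 .$$
The right side is at least $1/2$ near $z=0$, at most $2$ on $[0,z_2]$, and negative near $z_2$. Carathéodory's theorem gives existence, and these bounds give (a).

The $y$-derivative of the right side is $1-(a+v)z^{-2}\le-c$. Therefore
$$\frac d{dr}|y-\tilde y|\le-c|y-\tilde y|+2|v-\tilde v|+|e-\tilde e| .$$
This proves uniqueness. It also bounds $|y-\tilde y|$ by $C\hat r$ times the norms in (b). Dividing by $\tilde y\ge c\hat r$ gives (b).

If $\tilde\tau<\tau$, then $0\le y-\tilde y\le2\log(\tau/\tilde\tau)$ for $t\ge\tilde\tau$. Backward evolution preserves order and does not increase this difference, which gives (c).

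Part (d) follows from Arzelà–Ascoli for $y$, the integrated equation and uniqueness. ∎

When $v=e=0$, the solution is $z_0(r)$, where $z_0^2z_0'=F(z_0)$. The image of $e^{-r}dr$ under $z_0$ is $\mu_a$. Integrating by parts, and then using the definition of $F$, we get
$$\int F\,d\mu_a=m\in(0,1),\qquad\int z\,d\mu_a=\frac1a .\tag{6}$$

Now let $q\in L^\infty(2,\infty)$ satisfy $|q|\le\eta$. Define
$$w(t)=t^{1/3}\int_t^\infty q(s)s^{-4/3}\,ds,\qquad v=w-q .\tag{7}$$
Then $|w|\le3\eta$, $|v|\le4\eta$, and
$$t\dot w=w/3-q,\qquad \partial_t(t^{2/3}w)=t^{-1/3}v .\tag{8}$$
Let $Z(t,\tau)$ solve (5) with this $v$ and with $e=0$.

If droplets are inserted at the rate $n(\tau)\tau^{-2}$, their rescaled moments at time $t$ are
$$\langle\varphi\rangle(t)=t\int_t^\infty\varphi(Z(t,\tau))\,n(\tau)\,\frac{d\tau}{\tau^2}.$$
Write $M=\langle z^3/3\rangle$ for the rescaled volume density.

**Lemma 4 (insertion rule).** There is a unique $n\in L^\infty(2,\infty)$ such that
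$$\langle F\rangle=m+w/a\qquad\text{for all }t\ge2.\tag{9}$$
The map $q\mapsto n$ is weak-* continuous. For two inputs and any $t\ge2$,
$$|n-1|\le C\eta,\qquad\|n-\tilde n\|_{L^\infty(t,\infty)}\le C\|q-\tilde q\|_{L^\infty(t,\infty)} .\tag{10}$$
Moreover,
$$\Big|\langle\varphi\rangle-\int\varphi\,d\mu_a\Big|\le C\eta\|\varphi\|_{C^1},\tag{11}$$
$$t\dot M=\langle(a+v(t))z-1\rangle,\qquad M-t\dot M=m+q/a+O(\eta^2).\tag{12}$$

*Proof.* Put
$$\kappa(t,\tau)=t\,\partial_tF(Z)=(aZ^{-2}-1)\big(F(Z)-v(t)Z\big),$$
$$\mathcal Kn(t)=\int_0^\infty\kappa(t,te^r)\,n(te^r)\,e^{-r}dr .$$
Lemma 3(a) gives $|\kappa|\le C\hat r^{-2/3}$. Since $F(Z(t,\tau))=1-\int_t^\tau\kappa(s,\tau)\,ds/s$, Fubini's theorem gives
$$t^{-1}\langle F\rangle(t)=\int_t^\infty(n-\mathcal Kn)(s)\,\frac{ds}{s^2}.$$
By (8), condition (9) is therefore equivalent to
$$n-\mathcal Kn=m+\frac1a\Big(\frac23w+q\Big).\tag{13}$$

For $q=0$ the kernel is $-\frac d{dr}F(z_0(r))\ge0$. By (6), its integral against $e^{-r}$ is $1-m$. Thus $\|\mathcal K\|=1-m$ in this case, and $n=1$ solves (13).

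For two inputs, let $d=\|q-\tilde q\|_{L^\infty(t,\infty)}$. Lemma 3(a,b) gives $|\kappa-\tilde\kappa|\le Cd\,\hat r^{-2/3}$ at almost all times after $t$. Hence $\|\mathcal K-\tilde{\mathcal K}\|\le Cd$ on $L^\infty(t,\infty)$. In particular, $\|\mathcal K\|\le1-m/2$ for small $\eta$. The Neumann series gives existence, uniqueness and (10).

If $q^\nu\to q$ weak-*, then $w^\nu$ and $Z^\nu$ converge pointwise and boundedly. Every weak-* limit point of $n^\nu$ therefore satisfies (9), and so equals $n$.

Estimate (11) follows from (10) and Lemma 3(b). Differentiating $M=\int_2^\infty(tZ^3/3)\,n\,\tau^{-2}d\tau$ and using (5) gives the first identity in (12). Finally, by (6), (9) and (11),
$$M-t\dot M=\langle F\rangle-v\langle z\rangle=m+\frac{w-v}a+O(\eta^2).\qquad∎$$

## 4. The fixed-point map

Put $\delta=\eta^2$, so that $\varepsilon\le\delta^{10}$ and $T=\delta8^K$. Define an averaging length $\lambda$ and the screening length $\xi$ by
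$$\lambda(t)=\delta^{-2}\varepsilon^{-1}t^{1/3},\qquad\xi(t)^2=\frac{a\,t^{2/3}}{4\pi\varepsilon^3}.$$
They satisfy $\lambda/\xi\le C\delta^3$.

### 4.1 The order of insertion

We use a van der Corput ordering of the lattice. Let $b_i$, $i\ge0$, denote the binary digits of a 2-adic integer. Set
$$\theta_k=\sum_{0\le i<K}\big(b_i(k_1+\tfrac13)+2b_i(k_2)+4b_i(k_3)\big)8^{-i-1}+\tfrac128^{-K},$$
with $8^{-\infty}=0$.

The digits of $k_1+\frac13$ are not eventually constant, so $\theta_k\in(0,1)$ is never an endpoint of the intervals below. For finite $p\le K$, the first $p$ octal digits of $\theta_k$ correspond bijectively to $k$ modulo $2^p$. This gives the following property.

**(D)** For each finite $p\le K$ and $0\le i<8^p$, the set $\{k:i8^{-p}<\theta_k<(i+1)8^{-p}\}$ is a coset of $2^p\mathbb Z^3$.

### 4.2 The unknowns

Let $\mathcal X$ be the set of pairs $(q,(f_k)_{k\in\mathbb Z^3})$, with $q\in L^\infty(\mathbb R^3\times(2,\infty))$ and $f_k\in L^\infty(S^2\times(2,\infty))$, such that for almost every $t$
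$$\|q(\xi(t)\,\cdot\,,t)\|_{C^{3/2}(\mathbb R^3)}\le\eta,\qquad\|f_k(t)\|_{1/2}\le\delta .\tag{14}$$
If $K<\infty$, we also require period $2^K/\varepsilon$ in $x$ and period $2^K$ in $k$. All constructions below preserve periodicity.

Give $\mathcal X$ the product of the weak-* topologies. The constraints are convex, and they are closed by Mazur's lemma in $L^2_{\rm loc}$ and Arzelà–Ascoli. Thus $\mathcal X$ is nonempty, convex, compact and metrizable.

Fix $(q,f)\in\mathcal X$. Applying Section 3 to $q(x,\cdot)$ for each $x$ defines $w,v,Z,n,\langle\cdot\rangle$ and $M$ as functions of $x$ as well. Since $\xi$ is increasing,
$$\|w(\xi(t)\,\cdot\,,t)\|_{C^{3/2}}+\|v(\xi(t)\,\cdot\,,t)\|_{C^{3/2}}\le7\eta .\tag{15}$$

### 4.3 The droplets

Let $N(x,t)=\int_t^\infty n(x,\tau)\tau^{-2}d\tau$. Both $n$ and $tN$ take values in $[\frac12,\frac32]$. For $0<\theta<N(x,2)$, define $\tau(x,\theta)$ by $N(x,\tau)=\theta$. For larger $\theta$, put $\tau(x,\theta)=2$.

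Set $\tau_k=\tau(x_k,\theta_k)$. Then droplet $k$ is alive at time $t$ exactly when $\theta_k<N(x_k,t)$.

**Radii, backward in time.** Let $z_k$ solve (5) with data $\tau_k$, $v(x_k,\cdot)$ and $e=f_k^0$. Put
$$R_k=t^{1/3}z_k,\qquad\beta_k=(a+v(x_k,t))z_k-1\in[-1,1].$$

**Centres and shapes, forward in time.** On $[2,\tau_k)$ solve
$$R_k^2\dot c_k=f_k^1,\quad c_k(2)=x_k;\qquad R_k^3\dot h_k=-A_{\beta_k}h_k+f_k^\perp,\quad h_k(2)=0 .$$

Together these equations say that
$$P_k=\beta_k-A_{\beta_k}h_k+f_k .\tag{16}$$
Lemma 2, in the time variable $s=\int_2^tR_k^{-3}$, gives
$$\|h_k\|_{7/2}\le C\delta,\qquad\|J_{h_k}P_k-\beta_k\|_{1/2}\le C\delta .\tag{17}$$

By Lemma 3(a), $R_k(s)^3\ge c\min(s,\tau_k-s)$. Therefore
$$\int_2^t|\dot c_k|\,ds\le C\delta\int_2^t\big(s^{-2/3}+(t-s)^{-2/3}\big)ds\le C\delta t^{1/3}.$$
So droplet $k$ lies in $B(x_k,2t^{1/3})$ and shrinks to a point at time $\tau_k$.

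Let $t\in I$. All living droplets have $\theta_k<2/t$. Apply (D) with the largest $p$ such that $8^p\le t/2$. For distinct living droplets this gives
$$|x_k-x_{k'}|\ge t^{1/3}/(3\varepsilon).\tag{18}$$
Hence the droplets have disjoint closures. Also, each ball of radius $2\lambda$ contains at most
$$C\delta^{-6}=C\lambda^3\varepsilon^3/t\tag{19}$$
living sites.

Let $\chi_k$ be the indicator function of droplet $k$, set equal to zero for $t\ge\tau_k$, and let $\chi=\sum_k\chi_k$. By (17), each measure $\dot\chi_k(t)$ has total variation at most $C$. The volume tends to zero at $\tau_k$, so extinction adds no further term to $\partial_t\chi$.

### 4.4 Local averages

Write $\sigma_\lambda=\lambda^{-3}\sigma(\cdot/\lambda)$.

**Lemma 5.** Let $\sigma\in C_c^1(B(0,1))$ and $\varphi\in C^1[0,2]$ have $C^1$ norms at most $1$. For all $x$ and all $t\in I$,
$$\frac t{\varepsilon^3}\sum_{k\text{ alive}}\sigma_\lambda(x-x_k)\,\varphi(z_k(t))=\Big(\int\sigma\Big)\langle\varphi\rangle(x,t)+O(\delta).$$

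*Proof.* Choose $p$ with $\delta/8<t8^{-p}\le\delta$. Then $p\le K$. Divide $(0,1)$ into intervals $\mathcal J$ of length $8^{-p}$. By (D), the sites with $\theta_k\in\mathcal J$ form a cubic lattice of spacing $2^p/\varepsilon\le\delta\lambda$. Comparing Riemann sums with integrals gives
$$\frac t{\varepsilon^3}\sum_{\theta_k\in\mathcal J}\sigma_\lambda(x-x_k)=t|\mathcal J|\Big(\int\sigma+O(\delta)\Big),\qquad\frac t{\varepsilon^3}\sum_{\theta_k\in\mathcal J}|\sigma_\lambda(x-x_k)|\le Ct|\mathcal J| .\tag{20}$$

Define $\Phi(\theta)=\varphi(Z(x;t,\tau(x,\theta)))$ for $\theta<N(x,t)$, and $\Phi(\theta)=0$ otherwise. By Lemma 3(c), $\Phi$ has total variation at most $C$. It vanishes for $\theta\ge2/t$, and $t\int_0^1\Phi=\langle\varphi\rangle(x,t)$. Since $t|\mathcal J|\le\delta$, summing (20) over $\mathcal J$ gives
$$\frac t{\varepsilon^3}\sum_k\sigma_\lambda(x-x_k)\Phi(\theta_k)=\Big(\int\sigma\Big)\langle\varphi\rangle(x,t)+O(\delta).$$

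It remains to compare this sum with the one in the statement. If $|x-x_k|\le\lambda(t)$, then (14) gives $|q(x,s)-q(x_k,s)|\le C\delta^3$ for almost every $s\ge t$. The same bound holds for $v$. By (10),
$$|N(x,s)-N(x_k,s)|\le C\delta^3/s\qquad(s\ge t).$$

Suppose that both $\tau_k$ and $\tau(x,\theta_k)$ exceed $t$. Since $-s\partial_s\log N\in[\frac13,3]$, their logarithms differ by at most $C\delta^3$. Lemma 3(b,c) and $|f_k^0|\le\delta$ then give $|\varphi(z_k(t))-\Phi(\theta_k)|\le C\delta$. By (20), these indices contribute a total error $O(\delta)$.

If exactly one of the two times exceeds $t$, then $|\theta_k-N(x,t)|\le C\delta^3/t$. Such $\theta_k$ lie in at most three intervals $\mathcal J$, so these indices also contribute $O(\delta)$. The remaining indices contribute to neither sum. ∎

Fix a radial function $\zeta\in C_c^\infty(B(0,1))$ with $\zeta\ge0$ and $\int\zeta=1$. For $t\in I$ put
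$$\rho=(4\pi\varepsilon^3)^{-1}\zeta_\lambda*\chi,\qquad D=\rho-M .$$

**Lemma 6.** We have $|D|+t|\partial_tD|\le C\delta$.

*Proof.* By (17), each living droplet satisfies
$$\int\chi_k=4\pi t\big(z_k^3/3+O(\delta)\big),\qquad\int\dot\chi_k=4\pi\beta_k+O(\delta).$$
On droplet $k$, replacing $\zeta_\lambda(x-\cdot)$ by $\zeta_\lambda(x-x_k)$ causes an error of at most $C\lambda^{-4}t^{1/3}\le C\delta\lambda^{-3}$. By (19) and Lemma 5, $\rho=M+O(\delta)$.

Next, $t\partial_t\zeta_\lambda=\tilde\zeta_\lambda$, where $\tilde\zeta=-\frac13\operatorname{div}(x\zeta)$ has integral zero. The same replacement gives
$$t\partial_t\rho=\frac t{\varepsilon^3}\sum_{k\text{ alive}}\Big(\tilde\zeta_\lambda(x-x_k)\frac{z_k^3}3+\zeta_\lambda(x-x_k)\beta_k\Big)+O(\delta).$$
In this sum, $\beta_k=(a+v(x,t))z_k-1+O(\delta)$ by (15). Lemma 5 and (12) give $t\partial_t\rho=t\partial_tM+O(\delta)$. ∎

If $T<\infty$, define $D(x,t)=D(x,T)$ and $\rho=M+D$ for $t>T$. In all cases $\rho$ is then bounded and locally Lipschitz in $t\in[2,\infty)$, and Lemma 6 holds on this whole interval.

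### 4.5 The new $q$

Define
$$b=q-a(\rho-t\partial_t\rho-m),\qquad\hat q=(1-\xi(t)^2\Delta)^{-1}b .\tag{21}$$
By (12) and Lemma 6, $|b|\le C\eta^2$. This cancellation of the term linear in $q$ is the purpose of the insertion rule.

The operator $(1-\Delta)^{-1}$ is convolution with $e^{-|x|}G(x)$, and it maps $L^\infty$ boundedly into $C^{3/2}$. Hence
$$\|\hat q(\xi(t)\,\cdot\,,t)\|_{C^{3/2}}\le C\eta^2\le\eta .\tag{22}$$

### 4.6 The new $f_k$

We split the Newtonian kernel in the manner of Ewald. Let $G^\lambda=G-\zeta_\lambda*G$. By Newton's theorem, $G^\lambda$ and $\partial_tG^\lambda$ vanish outside $B(0,\lambda)$. By scaling, for $0\le p\le2$,
$$|\nabla^pG^\lambda(x)|\le C|x|^{-1-p},\qquad|\nabla^p(\zeta_\lambda*G)|+t|\nabla^p\partial_tG^\lambda|\le C\lambda^{-1-p}.\tag{23}$$

For $t\in I$ define
$$\psi=t^{2/3}w-G^\lambda*\chi,\qquad u=at^{-1/3}+\partial_t\psi .\tag{24}$$
By (8),
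$$u=t^{-1/3}(a+v)-(\partial_tG^\lambda)*\chi-\sum_kG^\lambda*\dot\chi_k .\tag{25}$$
The sum is locally finite. So $u$ is locally integrable, and it is continuous in $x$ for almost every $t$.

For a living droplet $k$, write $u=U_k-G*\dot\chi_k$. Then $U_k=t^{-1/3}(a+v)+Y_k$, where
$$\begin{aligned}Y_k&=\partial_t(G*\chi_k-G^\lambda*\chi)\\&=\zeta_\lambda*G*\dot\chi_k-\sum_{k'\ne k}G^\lambda*\dot\chi_{k'}-(\partial_tG^\lambda)*\chi .\end{aligned}\tag{26}$$
Each droplet has volume at most $Ct$, and each $\dot\chi_{k'}$ has total variation at most $C$. Thus (18), (19) and (23) give
$$|\nabla^pY_k|\le C\delta^{-6}(\varepsilon t^{-1/3})^{1+p}\quad\text{on }B(x_k,3t^{1/3}),\qquad0\le p\le2 .\tag{27}$$

We have $R_kU_k\circ X_k=1+\beta_k+g_k$, where
$$g_k=z_k\big(v(X_k,t)-v(x_k,t)\big)+R_kY_k(X_k,t).$$
The map $t^{-1/3}(X_k-x_k)$ is bounded in $C^{7/2}$. So (15) and (27) give
$$\|g_k\|_{3/2}\le C\big(t^{1/3}/\xi+\delta^{-6}\varepsilon\big)\le C\delta^4 .$$

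Define $\hat f_k=\mathcal N(h_k,\beta_k,g_k)$ for $t<\min(\tau_k,T)$, and $\hat f_k=0$ afterwards. Lemma 1 and (17) give
$$\|\hat f_k\|_{1/2}\le C\delta^2\le\delta .\tag{28}$$

By (22) and (28), the map $(q,f)\mapsto(\hat q,\hat f)$ sends $\mathcal X$ into itself.

## 5. Continuity

**Lemma 7.** The map $(q,f)\mapsto(\hat q,\hat f)$ is continuous on $\mathcal X$.

*Proof.* We use an elementary observation, which follows by mollifying in $x$.

**(W)** Suppose that $B^\nu(x,t)\to B(x,t)$ weak-*, with a uniform Lipschitz bound in $x$. If continuous paths $x^\nu(t)$ converge uniformly to $x(t)$, then $B^\nu(x^\nu(t),t)\to B(x(t),t)$ weak-* in $t$.

Let $(q^\nu,f^\nu)\to(q,f)$ in $\mathcal X$.

*Radii.* By (W), the functions $q^\nu(x,\cdot)$ and $v^\nu(x,\cdot)$ converge weak-* for every $x$. By Lemma 4, so does $n^\nu(x,\cdot)$. Hence $N^\nu\to N$ and $M^\nu\to M$ pointwise. Since $N$ is continuous and strictly decreasing in $t$, we get $\tau_k^\nu\to\tau_k$. Lemma 3(d) then gives $z_k^\nu\to z_k$ uniformly, and so $\beta_k^\nu\to\beta_k$ weak-*.

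*Centres and shapes.* Fix a compact interval $I'=[2,t']\subset I\cap[2,\tau_k)$. On $I'$ the radii $R_k^\nu$ are bounded below for large $\nu$. The centre $c_k^\nu$ and each spherical harmonic coefficient of $h_k^\nu$ solve linear ordinary differential equations whose coefficients and sources converge weak-*. By Arzelà–Ascoli and uniqueness, these solutions converge uniformly. With (17), it follows that
$$h_k^\nu\to h_k\quad\text{in }C(I';C^{13/4}).\tag{29}$$

*The output $\hat q$.* For $t\ge\tau_k$, the volume of droplet $k$ tends to zero as $\nu\to\infty$. Together with the preceding step, this gives $\chi^\nu(t)\to\chi(t)$ in $L^1_{\rm loc}$ for every $t\in I$. Hence $\rho^\nu\to\rho$ pointwise and boundedly, also for $t>T$.

The functions $b^\nu$ in (21) are uniformly bounded and converge in distributions, so they converge weak-*. The resolvent in (21) is the adjoint of a bounded operator on $L^1(\mathbb R^3\times(2,\infty))$. Thus $\hat q^\nu\to\hat q$ weak-*.

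*The output $\hat f_k$.* The first line of (26) shows that $Y_k^\nu\to Y_k$ in distributions. By (15), (27) and (W), we have $g_k^\nu(\omega,\cdot)\to g_k(\omega,\cdot)$ weak-* on $I'$ for each $\omega$. The $g_k^\nu$ are bounded in $C^{3/2}$, so their integrals over any subinterval of $I'$ converge in $C^{5/4}$.

Use (A) with $\alpha=1/4$. By (29), replacing $h_k^\nu$ by $h_k$ in $\mathcal N(h_k^\nu,\beta_k^\nu,g_k^\nu)$ causes an error that tends to zero uniformly on $I'$. We may then approximate $h_k$ in $C^{13/4}$ by a step function of time, with an arbitrarily small error that is uniform in $\nu$.

For fixed $h$, the map $(\beta,g)\mapsto\mathcal N(h,\beta,g)$ is affine and continuous from $\mathbb R\times C^{5/4}$ to $C^{1/4}$. Hence the integrals of $\hat f_k^\nu$ over subintervals of $I'$ converge to those of $\hat f_k$.

Finally, the $\hat f_k^\nu$ are uniformly bounded and vanish after $\min(\tau_k^\nu,T)$, which converges to $\min(\tau_k,T)$. So $\hat f_k^\nu\to\hat f_k$ weak-* on $S^2\times(2,\infty)$. This includes the case $\tau_k=2$. ∎

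## 6. Proof of the theorem

By the Schauder–Tychonoff theorem, a continuous self-map of a nonempty compact convex subset of a locally convex Hausdorff space has a fixed point. Let $(q,f)=(\hat q,\hat f)$ be a fixed point in $\mathcal X$.

**The boundary condition.** Since $f_k=\mathcal N(h_k,\beta_k,g_k)$, equation (16) is exactly (4). By Lemma 1, $u=H$ on every living droplet for almost every $t\in I$.

**The bulk equation.** Since $q=\hat q$, equation (21) gives
$$\Delta(t^{2/3}q)=4\pi\varepsilon^3(\rho-t\partial_t\rho-m)=-4\pi\varepsilon^3\,t^2\,\partial_t\Big(\frac{\rho-m}t\Big).$$
By (7) and the boundedness of $\rho$,
$$\Delta(t^{2/3}w)=t\int_t^\infty\Delta(s^{2/3}q)\,\frac{ds}{s^2}=4\pi\varepsilon^3(\rho-m).$$
For $t\in I$, the right side equals $\zeta_\lambda*\chi-\phi$. Also $\Delta(G^\lambda*\chi)=\zeta_\lambda*\chi-\chi$. Thus (24) gives
$$\Delta\psi=\chi-\phi .$$
Differentiating in time yields $\Delta u=\partial_t\chi$. We have therefore constructed a droplet solution of (1).

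**Assertion 1** was proved in Section 4.3.

**Assertion 2.** By (18), at most one droplet comes within distance $t^{1/3}/(10\varepsilon)$ of a given point. It contributes at most $Ct^{1/3}$ to $|\nabla G^\lambda*\chi|$. By (19) and (23), all other droplets together contribute at most $C\delta^{-6}\varepsilon^2t^{1/3}$. By (15), $|\nabla(t^{2/3}w)|\le Ct^{2/3}/\xi$. Hence $|\nabla\psi|\le Ct^{1/3}$.

At distance at least $t^{1/3}$ from $\Omega(t)$, the same splitting in (25) gives
$$|u|\le C(1+\delta^{-6}\varepsilon)t^{-1/3}\le Ct^{-1/3}.$$

**Assertion 3.** Let $Q$ have side at least $\lambda/\eta=\eta^{-5}\varepsilon^{-1}t^{1/3}$. Apply Lemma 5 with $\sigma=\zeta$, use (11), and average over $x\in Q$.

The integral $\int_Q\zeta_\lambda(x-x_k)\,dx$ lies in $[0,1]$. It equals $1_Q(x_k)$ unless $x_k$ is within distance $\lambda$ of $\partial Q$. By (18), there are at most $C\eta\,\varepsilon^3|Q|/t$ living sites in that boundary layer. This proves (2).

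By (17), droplet $k$ has area $4\pi t^{2/3}z_k^2(1+O(\delta))$. Every droplet that meets $\partial Q$ has its site in the same boundary layer. So (2), applied to a multiple of $\varphi(z)=z^2$, gives
$$\frac{\operatorname{Area}(\partial\Omega(t)\cap Q)}{|Q|}=4\pi\varepsilon^3t^{-1/3}\Big(\int z^2\,d\mu_a+O(\eta)\Big),$$
which is (3). For a period cell, apply these estimates to a large cube made of period cells. ∎

## References

[AF] N. Alikakos, G. Fusco, *Ostwald ripening for dilute systems under quasistationary dynamics*, Comm. Math. Phys. 238 (2003).

[CNO] S. Conti, B. Niethammer, F. Otto, *Coarsening rates in off-critical mixtures*, SIAM J. Math. Anal. 37 (2006).

[DX] F. Dai, Y. Xu, *Approximation Theory and Harmonic Analysis on Spheres and Balls*, Springer, 2013.

[E] C. Eichenberg, *Special solutions to a non-linear coarsening model with local interactions*, arXiv, 2018.

[KO] R. V. Kohn, F. Otto, *Upper bounds on coarsening rates*, Comm. Math. Phys. 229 (2002).

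[LR] M. Lanza de Cristoforis, L. Rossi, *Real analytic dependence of simple and double layer potentials upon perturbation of the support and of the density*, J. Integral Equations Appl. 16 (2004).

[N] B. Niethammer, *Derivation of the LSW-theory for Ostwald ripening by homogenization methods*, Arch. Ration. Mech. Anal. 147 (1999).

[NO] B. Niethammer, F. Otto, *Ostwald ripening: the screening length revisited*, Calc. Var. Partial Differential Equations 13 (2001).

[NP] B. Niethammer, R. Pego, *Non-self-similar behavior in the LSW theory of Ostwald ripening*, J. Stat. Phys. 95 (1999).

[NPW] F. Narcowich, P. Petrushev, J. Ward, *Decomposition of Besov and Triebel–Lizorkin spaces on the sphere*, J. Funct. Anal. 238 (2006).
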